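\documentclass{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cV}{\mathcal{V}}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{de}[teo]{Definition}

\begin{document}

\title[Vertex-transitive graphs of arbitrary valency]{On the base size and the number of automorphisms of vertex-transitive graphs of arbitrary valency}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a vertex-transitive group of automorphisms of a connected $d$-valent graph on $n$ vertices. We show that either $G$ has a characteristically simple normal subgroup acting unfaithfully on its orbits, as happens for the Praeger-Xu graphs, or $|G|\le n^{f(d)}$ and every non-identity element of $G$ moves at least $1/(cd)$ of the vertices and of the edges. Here $c$ is an absolute constant. If certain covers of the exceptional graphs are also excluded, then $G$ has a base of size at most $cd$. The main tool extends the solution of Babai's base size conjecture from primitive groups to all transitive groups whose point stabilizer contains no non-identity subnormal subgroup.
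\end{abstract}

\maketitle

\section{Introduction}
Several theorems single out the Praeger-Xu graphs and their splittings among the connected $4$-valent arc-transitive and $3$-valent vertex-transitive graphs. Leave these two families and finitely many other graphs aside. Then a vertex-stabilizer has order at most linear in the number of vertices, by Poto\v{c}nik, Spiga and Verret~\cite{PSV}. A non-identity automorphism fixes at most $1/3$ of the vertices, by Poto\v{c}nik and Spiga~\cite{PS}, and at most $1/3$ of the edges, by Barbieri, Grazian and Spiga~\cite{BGS}. In valency $3$, some two vertices have trivial pointwise stabilizer, by Barbieri, Sabatini and Spiga~\cite{BSS}.

The last three papers all raise the question of higher valency, and they name the same obstacle: one has to know which graphs take the place of the Praeger-Xu graphs. In~\cite{BSS} this is described as a longstanding open problem. We show that one family is responsible for all three phenomena, in every valency. We call $(\Gamma,G)$ a \textbf{Praeger-Xu pair} if the vertex-transitive group $G\le\Aut(\Gamma)$ has a characteristically simple normal subgroup acting unfaithfully on its orbits. A \textbf{base} is a set of vertices with trivial pointwise stabilizer.

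\begin{teo}\label{thm:base}
There is an absolute constant $c$ with the following property. Let $\Gamma$ be a finite connected graph of valency $d\ge2$ and let $G\le\Aut(\Gamma)$ be vertex-transitive. Then at least one of the following holds:
\begin{enumerate}
\item\label{base1} $G$ has a base of size at most $cd$;
\item\label{base2} $(\Gamma,G)$ is a Praeger-Xu pair;
\item\label{base3} for some prime $p$, the group $G$ has a normal $p$-subgroup which is not semiregular and whose Frattini subgroup is semiregular.
\end{enumerate}
\end{teo}

In part~\eqref{base3}, $\Gamma$ is a regular cover of a multigraph with the structure in part~\eqref{base2}. For the order of $G$, and for fixed vertices and edges, these covers are not exceptional.

\begin{teo}\label{thm:order}
There are an absolute constant $c$ and a function $f$ with the following property. Let $\Gamma$ be a finite connected graph of valency $d\ge2$ and let $G\le\Aut(\Gamma)$ be vertex-transitive. If $(\Gamma,G)$ is not a Praeger-Xu pair, then
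\begin{enumerate}
\item\label{order1} every non-identity element of $G$ moves at least $1/(cd)$ of the vertices and at least $1/(cd)$ of the edges;
\item\label{order2} $|G|\le|V\Gamma|^{f(d)}$.
\end{enumerate}
\end{teo}

Section~\ref{sec:PX} describes Praeger-Xu pairs and gives examples. When $d=4$ and $G$ is edge-transitive, the graphs which occur are exactly the Praeger-Xu graphs. The complete graph $K_{d+1}$ shows that the bounds $cd$ and $1/(cd)$ have the right order of magnitude, and that $f$ must grow with $d$. When the vertex-stabilizers are soluble, the proofs give an absolute constant in place of $cd$. We do not compute $c$, so the precise constants in valency $3$ and $4$ are not recovered. We also do not know whether part~\eqref{base3} of Theorem~\ref{thm:base} can be omitted.

Both theorems rest on the following result, which we also prove here. It depends on the classification of the finite simple groups.

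\begin{teo}\label{thm:group}
There is an absolute constant $c$ with the following property. Let $H$ be a subgroup of a finite group $G$ and let $m\ge5$. Suppose that $H$ has no section isomorphic to $\Alt(m)$ and contains no non-identity subnormal subgroup of $G$. Then some collection of at most $cm$ conjugates of $H$ has trivial intersection.
\end{teo}

Babai conjectured that a primitive group with no section $\Alt(m)$ has base size bounded in terms of $m$. This was proved by Gluck, Seress and Shalev~\cite{GSS}, and with a linear bound by Liebeck and Shalev~\cite{LS}; we use their result. Some restriction is needed for imprimitive groups, since $C_2\wr C_r$ has base size $r$ on $2r$ points. The closest earlier results that we know in this direction are Zenkov's theorem~\cite{Zen}, that $O_p(G)$ is the intersection of three Sylow $p$-subgroups, and Vdovin's work~\cite{Vdo} on soluble point stabilizers. In arbitrary valency, fixed vertices were studied in~\cite{LPS} for quasiprimitive local groups that force bounded vertex-stabilizers. We make no assumption on the local group. A different generalization of the Praeger-Xu construction is studied in~\cite{DW}.

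The proofs also give a statement without exceptions. There are always at most $cd$ vertices whose pointwise stabilizer has exponent bounded in terms of $d$, and one vertex suffices when $G$ is soluble; see Corollary~\ref{cor:exp}.

\subsection{Structure of the paper}
Section~\ref{sec:notions} fixes the notation and discusses Praeger-Xu pairs. Section~\ref{sec:prelim} contains the results on simple and nilpotent groups that we need. Theorems~\ref{thm:group}, \ref{thm:base} and~\ref{thm:order} are proved in Sections~\ref{sec:group}, \ref{sec:base} and~\ref{sec:order}, respectively.

\section{The main characters}\label{sec:notions}

\subsection{Group-theoretic notions}
All groups are finite, and the constants implied by $O(\cdot)$ are absolute. We write $F(G)$, $F^*(G)$ and $\Phi(G)$ for the Fitting, generalized Fitting and Frattini subgroups of $G$.

For $m\ge5$, let $\cX_m$ be the class of groups with no section isomorphic to $\Alt(m)$. It contains the soluble groups and is closed under subgroups, quotients and extensions. Thus every group $G$ has a largest normal subgroup in $\cX_m$, which we denote by $R_m(G)$. Let $\cV_d$ be the class of sections of direct powers of $\Sym(d)$. It is closed under subgroups, quotients and direct products.

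We say that some subgroups \textbf{meet inside} $Y$ if their intersection is contained in $Y$. For a core-free subgroup $H$ of $G$, let $b(G,H)$ be the least number of conjugates of $H$ that meet trivially. This is the minimum size of a base for $G$ on the cosets of $H$.

\begin{lem}\label{lem:easy}
Let $H\le G$ and $N\unlhd G$.
\begin{enumerate}
\item\label{easy1} If $H\cap N=1$ and $x\in N$, then $H\cap H^x=C_H(x)$.
\item\label{easy2} If $s$ conjugates of $H$ meet inside $N$, and $t$ conjugates of $H\cap N$ meet trivially, then $s+t$ conjugates of $H$ meet trivially.
\item\label{easy3} If $s$ conjugates of $H$ meet inside a subgroup $K$, and $t$ conjugates of $K$ meet inside $Y$, then $st$ conjugates of $H$ meet inside $Y$.
\end{enumerate}
The last two parts remain true if all conjugating elements are required to lie in a given subgroup.
\end{lem}
\begin{proof}
If $h\in H\cap H^x$, then $h^{-1}xhx^{-1}\in H\cap N$. This gives~\eqref{easy1}. For the other parts, take respectively the union and the product of the two sets of conjugating elements.
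\end{proof}

We use part~\eqref{easy3} without further comment.

\subsection{Graph-theoretic notions}
Graphs are finite and simple. For the rest of Section~\ref{sec:notions}, $\Gamma$ is a connected graph of valency $d$, the group $G\le\Aut(\Gamma)$ is vertex-transitive, and $v$ is a vertex. The \textbf{local group} is the group induced by $G_v$ on the neighbourhood $\Gamma(v)$. A normal subgroup $N$ of $G$ is \textbf{semiregular} if $N_v=1$. The vertices of the \textbf{normal quotient} $\Gamma/N$ are the $N$-orbits, and two distinct orbits are adjacent when some edge joins them. This graph is connected, of valency at most $d$.

\begin{lem}\label{lem:local}
If $N\unlhd G$ and $N_v\ne1$, then $N_v$ moves a neighbour of $v$. If the local group lies in $\cX_m$, then so does $G_v$. In particular, $G_v\in\cX_m$ for $m=\max\{5,d+1\}$.
\end{lem}
\begin{proof}
If $N_v$ fixes $\Gamma(v)$ pointwise, then adjacent vertices have the same stabilizer in $N$, and so $N_v=1$. The pointwise stabilizers of the balls centred at $v$ form a normal series of $G_v$ whose factors embed in direct powers of the local group.
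\end{proof}

\subsection{Praeger-Xu pairs}\label{sec:PX}
We restate the definition.

\begin{de}
The pair $(\Gamma,G)$ is a \textbf{Praeger-Xu pair} if $G$ has a normal subgroup $N\cong T^r$, with $T$ simple and possibly of prime order, such that $N$ acts unfaithfully on each of its orbits on $V\Gamma$.
\end{de}

When $T$ has prime order, the condition says that $N$ is not semiregular. This is the property by which Praeger and Xu~\cite{PX} characterized their graphs. A non-abelian $T$ requires $d\ge5$, by Lemma~\ref{lem:local}. Hence, if $d=4$ and $G$ is edge-transitive, then $\Gamma$ is a Praeger-Xu graph $C(r,s)$; see~\cite[Section~2.3]{BGS}.

Praeger-Xu pairs have a concrete form. Choose a vertex in each $N$-orbit $x$, with stabilizer $N_x$. The vertices of $\Gamma$ become the pairs $(x,N_xg)$ with $g\in N$, and each $N$-orbit on edges has the form
\[
\{\,\{(x,N_xg),(y,N_y\zeta g)\}\mid g\in N\,\}
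\]
for some $x$, $y$ and some $\zeta\in N$. Each orbit sees only a proper quotient of $T^r$, and the stabilizers of adjacent vertices meet in a subgroup of index at most $d$ in both. In the abelian case, the $N_x$ are non-zero subspaces of $\mathbb{F}_p^r$ with trivial intersection. The graph $\Gamma/N$ has smaller valency than $\Gamma$, by Lemma~\ref{lem:local}.

For example, let $K\le\Sym(r)$ be transitive, let $S=S^{-1}$ be a generating set of $K$ with $1\notin S$, and let $B=\{1,\dots,s\}$ with $1\le s<r$. Take as vertices the pairs $(x,\varphi)$, where $x\in K$ and $\varphi\colon B^x\to\mathbb{F}_2$. For $\sigma\in S$, join $(x,\varphi)$ to $(\sigma x,\psi)$ if $\varphi$ and $\psi$ agree where both are defined. The group $\mathbb{F}_2^r\rtimes K$ is vertex-transitive, each standard basis vector fixes $1-s/r$ of the vertices, and a base has at least $r/s$ elements. Let $\rho=(1\,2\,\dots\,r)$. The choice $S=\{\rho,\rho^{-1}\}$ gives $C(r,s)$. For $s\ge2$, the choice $S=\{\rho,\rho^{-1},(1\,2)\}$ gives a connected $5$-valent graph lying over a Cayley graph of $\Sym(r)$ rather than over a cycle. An example with $T=\Alt(5)$ is the lexicographic product of a cycle with the edgeless graph on $5$ vertices.

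Now let $N$ be as in part~\eqref{base3} of Theorem~\ref{thm:base}. Then $\Gamma$ is a regular cover of its quotient by $\Phi(N)$, provided that loops, semi-edges and multiple edges are retained. The elementary abelian group $N/\Phi(N)$ acts on this quotient with non-identity vertex-stabilizers, so the quotient has the form described above.

\begin{lem}\label{lem:notPX}
If $(\Gamma,G)$ is not a Praeger-Xu pair, then every abelian normal subgroup of $G$ is semiregular, and every simple subnormal subgroup of $G$ contained in $G_v$ lies in $F(G)$.
\end{lem}
\begin{proof}
If $A\unlhd G$ is abelian and a prime $p$ divides $|A_v|$, then $\{a\in A\mid a^p=1\}$ is unfaithful on its orbits. If $T\le G_v$ is a non-abelian simple subnormal subgroup of $G$, then its normal closure $N$ is a direct power of $T$. Moreover $T\unlhd N$, so $T$ fixes $v^N$ pointwise. Both situations are excluded, and abelian subnormal subgroups lie in $F(G)$.
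\end{proof}

\section{Preliminary results}\label{sec:prelim}

\subsection{Results from the literature}
\begin{teo}\label{thm:quoted}
The following hold.
\begin{enumerate}
\item\label{q1} \textup{(\cite{HLM})} A primitive group $G$ of degree $n$ has a base of size at most $2\log|G|/\log n+25$.
\item\label{q2} \textup{(\cite[Theorem~1.3]{LS})} Let $M$ be a maximal subgroup of a non-abelian simple group $T$ which is not alternating. If $T$ is classical, assume that $M$ is irreducible on the natural module, and that $M$ is not an orthogonal subgroup of a symplectic group in characteristic $2$. Then $b(T,M)=O(1)$.
\item\label{q3} \textup{(\cite{GSS}, \cite[Theorem~1.4]{LS})} A primitive group in $\cX_m$ has a base of size $O(m)$.
\item\label{q4} \textup{(\cite[Corollary~1.5]{Mar})} A permutation group of degree $n$ in $\cX_m$ has order at most $m^n$.
\item\label{q5} \textup{(\cite[Theorem~1.2]{DHM})} A transitive group $G$ of degree $n$ admits a colouring of its domain, with at most $48|G|^{1/n}$ colours, that only the identity preserves.
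\end{enumerate}
\end{teo}

We also use the following standard facts; see~\cite{KL}. Every non-abelian simple group $T$ is $2$-generated and has soluble outer automorphism group. If $T$ is alternating of degree $n$ or classical of dimension $n$, then $|T|\le|T:M|^{O(n)}$ for every proper subgroup $M$ (see~\cite[Table~5.2.A]{KL}).

\subsection{Simple groups}
The goal here is Proposition~\ref{prop:simple}, in which the subgroup need not be maximal.

\begin{lem}\label{lem:outer}
Let $T$ be a non-abelian simple group and let $L\le\Aut(T)$ with $T\not\le L$. Then $3b(T,L\cap T)$ conjugates of $L$ by elements of $T$ meet trivially.
\end{lem}
\begin{proof}
Some $b(T,L\cap T)$ such conjugates have an intersection $K$ with $K\cap T=1$. If $T=\langle x,y\rangle$, then $K\cap K^x\cap K^y=C_K(T)=1$ by Lemma~\ref{lem:easy}\eqref{easy1}.
\end{proof}

Let $V$ have dimension $n$ over $\mathbb{F}_q$, and let $S$ be one of $\mathrm{SL}(V)$, $\mathrm{SU}(V)$, $\mathrm{Sp}(V)$, $\Omega(V)$. In the orthogonal case we assume that the associated bilinear form is non-degenerate. When there is a form, we write $\rad Y=Y\cap Y^\perp$. Call a subspace \textbf{balanced} if its dimension lies between $n/8$ and $7n/8$.

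\begin{lem}\label{lem:balanced}
If $n$ is sufficiently large and $Y$ is a balanced subspace, then $O(1)$ conjugates of its stabilizer $S_Y$ meet inside $Z(S)$.
\end{lem}
\begin{proof}
We have $|S|\le q^{n^2}$. If $S=\mathrm{SL}(V)$, then $S_Y$ is maximal of index at least $q^{7n^2/64}$, and Theorem~\ref{thm:quoted}\eqref{q1} applies.

In the other cases, put $j=\lfloor n/50\rfloor$. We claim that $\dim\rad(Y+Y^g)\ge j$ for some $g\in S$. If $\dim\rad Y\ge j$, take $g=1$. Otherwise, choose complements $Y_1$ and $Y_2$ to $\rad Y$ in $Y$ and in $Y^\perp$. They are non-degenerate, mutually perpendicular and of dimension at least $2j+2$. Hence they contain mutually perpendicular hyperbolic pairs $(e_i,f_i)$ and $(e_i',f_i')$ respectively, for $1\le i\le j$. Let $g$ fix every $e_i$, every $e_i'$ and every vector perpendicular to all these pairs, and let
\[
f_i^g=f_i+e_i',\qquad (f_i')^g=f_i'+\varepsilon e_i,
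\]
where $\varepsilon=1$ in the symplectic case and $\varepsilon=-1$ otherwise. This is an isometry. It lies in the unipotent radical of the stabilizer of the totally singular space spanned by the $e_i$ and $e_i'$, so $g\in S$. Now $Y+Y^g=Y+\langle e_1',\dots,e_j'\rangle$, and its radical contains every $e_i'$. The claim follows.

The singular vectors of $\rad(Y+Y^g)$ form a totally singular subspace $U$ of dimension $k\ge j-1$, and $S_Y\cap S_Y^g\le S_U$. The group $S_U$ lies in a maximal parabolic subgroup stabilizing a totally singular subspace of dimension at least $k$. That subgroup has index at least $q^{k(k-1)/2}$, and Theorem~\ref{thm:quoted}\eqref{q1} applies again.
\end{proof}

\begin{prop}\label{prop:simple}
If $L\in\cX_m$ is a proper subgroup of a non-abelian simple group $T$, then $b(T,L)=O(m)$.
\end{prop}
\begin{proof}
We have $b(T,L)\le b(T,M)$ for each maximal subgroup $M\ge L$. Thus Theorem~\ref{thm:quoted}\eqref{q2} deals with the sporadic and exceptional groups. If $T$ is alternating of degree $n$ or classical of dimension $n$, then Theorem~\ref{thm:quoted}\eqref{q1} gives $b(T,L)=O(n)$. We may therefore assume that $n/m$ exceeds a large absolute constant.

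\smallskip\noindent\textsc{Suppose $T=\Alt(n)$. }A subgroup whose support has size at most $n/2$ has a conjugate with disjoint support. It is therefore enough to find $O(m)$ conjugates of $L$ whose intersection has such a support.

Assume first that $n\ge m^{20}$. Let $g\in L$ move $s\ge n/4$ points. Its centralizer in the symmetric group on its support has order at most $s^{s/2}$, because $g$ has at most $s/2$ cycles there. Hence
\[
|g^T|\ge\frac{s!}{2s^{s/2}}\ge\frac12\left(\frac{\sqrt s}{e}\right)^{s}\ge\frac12(4m^8)^{n/4}>m^{2n}\ge|L|^2,
\]
by Theorem~\ref{thm:quoted}\eqref{q4}. For a uniformly random $x\in T$, the probability that $g\in L^x$ is less than $1/|L|$. So, for some $x$, every element of $L\cap L^x$ moves fewer than $n/4$ points. By the orbit-counting lemma, the elements of a permutation group move on average at least half of its support. Thus the support of $L\cap L^x$ has size less than $n/2$.

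Assume now that $n<m^{20}$, so $\log n=O(m)$. Let $n/2\le k\le n$, and consider a maximal subgroup of $\Alt(k)$ which is transitive or has an orbit of size between $k/4$ and $3k/4$. Its index is at least $2^{k/4}$: use Bochert's bound in the primitive case, and count partitions or subsets in the other cases. By Theorem~\ref{thm:quoted}\eqref{q1}, $O(\log n)$ of its conjugates meet trivially.

This settles the case where $L$ has an invariant set of size between $n/4$ and $3n/4$. Otherwise $L$ has an orbit $\Delta$ with $|\Delta|>3n/4$. The group $L^\Delta\cap\Alt(\Delta)$ is proper in $\Alt(\Delta)$, and it is transitive or has two orbits of equal size. So it lies in a maximal subgroup of the kind just considered. By Lemma~\ref{lem:outer}, the intersection of $O(\log n)$ suitable $\Alt(\Delta)$-conjugates of $L$ fixes $\Delta$ pointwise.

\smallskip\noindent\textsc{Suppose $T=S/Z(S)$ is classical. }Replace $L$ by its preimage in $S$. By Lemma~\ref{lem:balanced}, it is enough to find $O(1)$ conjugates of $L$ whose intersection stabilizes a balanced subspace. We may assume that $L$ itself stabilizes none.

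The sum of two $L$-submodules of dimension less than $n/8$ then has dimension less than $n/8$. Let $U$ be the largest such submodule. Dually, there is a smallest submodule $Y$ of dimension greater than $7n/8$. Put $Y_0=Y\cap U$. The module $W=Y/Y_0$ is irreducible and $\dim W>3n/4$. If there is a form, then $Y=U^\perp$ and $Y_0=\rad Y$.

In the linear case, let $I=\mathrm{GL}(W)$. Otherwise, let $I$ be the isometry group of the non-degenerate form induced on $W$. Here, if $V$ carries a quadratic form $Q$ that does not vanish on $Y_0$, then $q$ is even and we give $W$ only the induced symplectic form. Each element of $I$ lifts to an isometry of $Y$. In the last situation, one corrects a linear lift by adding multiples of a non-singular vector of $Y_0$. By Witt's lemma, the lift extends to an isometry of $V$. The isometry group of $V$, or $\mathrm{GL}(V)$ in the linear case, is soluble modulo $S$. Hence every perfect subgroup of $I$ is induced by elements of $S$ stabilizing $Y$ and $Y_0$.

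If $W$ is symplectic, $q$ is even and $L$ preserves a quadratic form on $W$ polarizing to the symplectic form, then replace $I$ by the corresponding orthogonal group. In all cases, let $S_0$ be the last term of the derived series of $I$, and let $Z$ be the group of scalars in $I$. Put $L_0=L^WZ\cap S_0$, where $L^W$ is the group induced on $W$. The quasisimple classical group $S_0$ has a section $\Alt(m)$, because $\dim W\ge2m+2$. So $L_0\ne S_0$.

We claim that $O(1)$ conjugates of $L_0$ in $S_0$ meet inside $Z$. If $L_0$ is reducible on $W$, then by Clifford's theorem it stabilizes a subspace of dimension between $\dim W/3$ and $\dim W/2$, and Lemma~\ref{lem:balanced} applies. Suppose that $L_0$ is irreducible. Then Theorem~\ref{thm:quoted}\eqref{q2} applies, unless $S_0$ is symplectic, $q$ is even and $L_0$ preserves a quadratic form polarizing to the symplectic form. Two such forms differ by the square of an $L_0$-invariant linear functional, so the form is unique. It is then preserved by $L$, contrary to the choice of $I$. This proves the claim.

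Apply Lemma~\ref{lem:outer} to $L^WZ/Z$. We obtain $O(1)$ conjugates of $L$, by elements of $S$ stabilizing $Y$ and $Y_0$, whose intersection acts on $W$ by scalars. This intersection stabilizes every subspace between $Y_0$ and $Y$, and one of these is balanced.
\end{proof}

\subsection{Products of simple groups}
Colouring the simple factors, as in the next proof, is a standard device; compare~\cite{DHM,Vdo,Zen}.

\begin{prop}\label{prop:product}
Let $M=T_1\times\dots\times T_\ell$ be a product of non-abelian simple groups, identified with its group of inner automorphisms. Let $H\le\Aut(M)$ lie in $\cX_m$ and contain no $T_i$. Then $O(m)$ conjugates of $H$ by elements of $M$ meet trivially.
\end{prop}
\begin{proof}
Put $K=H\cap M$, let $\pi_i\colon K\to T_i$ be the projection and let $N_i=\ker\pi_i$. We first reduce to the case where no $\pi_i$ is surjective.

Suppose that $\pi_i$ is surjective. Then $N_j\le N_i$ for some $j\ne i$. Indeed, otherwise $\pi_i(N_j)=T_i$ for all $j\ne i$, so an iterated commutator of these $N_j$ lies in $T_i$ and projects onto $T_i$, giving $T_i\le H$. Choose such a $j$ and call it $\theta(i)$. The graph with edges $\{i,\theta(i)\}$ has at most one cycle in each component, so it has a proper $3$-colouring. For each colour, choose an element of $M$ whose non-identity coordinates are exactly those of that colour. Let $x$ be the element for the colour of $i$, and let $k\in K\cap K^x$. The elements $k$ and $xkx^{-1}$ of $K$ agree in coordinate $\theta(i)$, and hence in coordinate $i$. Therefore $\pi_i(K\cap K^x)\le C_{T_i}(x_i)<T_i$. Replacing $H$ by an intersection of four conjugates, we may assume that $D_i=\pi_i(K)$ is proper for every $i$.

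The group $D=D_1\times\dots\times D_\ell$ lies in $\cX_m$ and is normalized by $H$. We may replace $H$ by $HD$, so that $H\cap M=D$. Given $J\subseteq\{1,\dots,\ell\}$, choose $x\in M$ with $x_i\notin D_i$ exactly when $i\in J$. If $h\in H\cap H^x$, then $x^hx^{-1}\in H\cap M=D$, and so $h$ stabilizes $J$. By Theorem~\ref{thm:quoted}\eqref{q4} and~\eqref{q5}, applied orbit by orbit, there are at most $48m$ sets $J$ such that an element of $H$ stabilizing them all normalizes each $T_i$. Hence $O(m)$ conjugates of $H$ by elements of $M$ meet inside $B=\prod_i\Aut(T_i)$.

Let $L_i$ be the projection of $H\cap B$ to $\Aut(T_i)$. As $B/M$ is soluble, so is $L_i/D_i$, and thus $T_i\not\le L_i$. By Proposition~\ref{prop:simple} and Lemma~\ref{lem:outer}, $O(m)$ conjugates of $L_i$ by elements of $T_i$ meet trivially. We can choose the conjugating elements in all coordinates at once, so the same holds for $H\cap B$ and $M$. Lemma~\ref{lem:easy}\eqref{easy2} completes the proof.
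\end{proof}

\begin{cor}\label{cor:radical}
If $H\le G$ and $H\in\cX_m$, then $O(m)$ conjugates of $H$ meet inside $R_m(G)$.
\end{cor}
\begin{proof}
The socle $M$ of $G/R_m(G)$ is a product of non-abelian simple groups outside $\cX_m$, and $G/R_m(G)$ embeds in $\Aut(M)$. Apply Proposition~\ref{prop:product} to the image of $H$.
\end{proof}

\subsection{Nilpotent groups}
This subsection is needed only for Theorem~\ref{thm:order}\eqref{order2}. A theorem of Thompson~\cite{Tho} implies that a nilpotent group $Y$ has a subgroup of class at most $2$ and index at most $|Y'|$. We need a characteristic subgroup of this kind, and we obtain it by averaging filtrations. The idea of choosing a canonical filtration by minimizing a strictly convex function goes back to Kempf~\cite{Kem}; see also~\cite{Der}.

\begin{lem}\label{lem:average}
Let $V$ and $L$ be abelian groups, and let $[\,\cdot,\cdot\,]\colon V\times V\to L$ be a bi-additive map whose values generate $L$. Let a group $X$ act on $V$ and $L$ by automorphisms, compatibly with this map. Suppose that $U<V$ and $L_0\le L$ satisfy $[U,U]\le L_0$ and $|V:U|=|L:L_0|$. Then there are $X$-invariant subgroups $U^*<V$ and $L^*\le L$ with
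\[
[U^*,U^*]\le L^*\quad\text{and}\quad|V:U^*|\le|L:L^*|^2.
\]
\end{lem}
\begin{proof}
A \textbf{weight} on an abelian group $A$ is a function $\alpha\colon A\to[0,1]$ such that $A^\alpha_s=\{x\mid\alpha(x)\le s\}$ is a subgroup for every $s\ge0$. For $k\in\{1,2\}$, put
\[
I_k(\alpha)=\int_0^\infty ks^{k-1}\log|A:A^\alpha_s|\,ds.
\]
The weights form a compact subset of $[0,1]^A$, on which $I_1$ and $I_2$ are continuous.

The \textbf{midpoint} of two weights $\alpha,\alpha'$ is the weight $\gamma$ given by
\[
A^\gamma_s=\sum_{a+b\le2s}\bigl(A^\alpha_a\cap A^{\alpha'}_b\bigr).
\]
We compute $I_k(\gamma)$. Let $a_1<a_2<\cdots$ and $b_1<b_2<\cdots$ be the values of $\alpha$ and $\alpha'$. Write $P_i=A^\alpha_{a_i}$ and $Q_j=A^{\alpha'}_{b_j}$, with $P_0=Q_0=0$, and put
\[
A_{ij}=P_i\cap Q_j,\qquad\mu_{ij}=\log|A_{ij}:A_{i-1,j}+A_{i,j-1}|.
\]
If $\mathcal D$ is a set of pairs $(i,j)$ closed under decreasing either coordinate, then
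\begin{equation}\label{eq:mu}
\log\Bigl|\sum_{(i,j)\in\mathcal D}A_{ij}\Bigr|=\sum_{(i,j)\in\mathcal D}\mu_{ij}.
\end{equation}
This follows by induction on removing a maximal pair $(i,j)$. Indeed, the remaining summands lie in $P_{i-1}+Q_{j-1}$, and this subgroup meets $A_{ij}$ in $A_{i-1,j}+A_{i,j-1}$. From~\eqref{eq:mu} we get
\[
I_k(\alpha)=\sum\mu_{ij}a_i^k,\qquad I_k(\alpha')=\sum\mu_{ij}b_j^k,\qquad I_k(\gamma)=\sum\mu_{ij}\Bigl(\frac{a_i+b_j}2\Bigr)^k.
\]
So $2I_1(\gamma)=I_1(\alpha)+I_1(\alpha')$ and $2I_2(\gamma)\le I_2(\alpha)+I_2(\alpha')$. If equality holds in the latter, then $\mu_{ij}=0$ whenever $a_i\ne b_j$. In that case~\eqref{eq:mu} shows that $A^\alpha_s$, $A^{\alpha'}_s$ and their intersection have the same order for all $s$, so $\alpha=\alpha'$.

Let $\mathcal W$ be the set of pairs $(\alpha,\beta)$ of weights on $V$ and $L$ such that
\[
[V^\alpha_s,V^\alpha_t]\le L^\beta_{s+t}\ \text{ for all }s,t\ge0,\qquad I_1(\alpha)=I_1(\beta)=\log|V:U|.
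\]
The first condition says that $\beta([x,y])\le\alpha(x)+\alpha(y)$, so $\mathcal W$ is compact. It is $X$-invariant, and it contains the pair of indicator functions of $V\setminus U$ and $L\setminus L_0$. By bi-additivity and the formula for $I_1$, it is closed under taking midpoints in both coordinates. Hence $I_2(\alpha)+I_2(\beta)$ attains its minimum on $\mathcal W$ at exactly one pair $(\alpha,\beta)$, and this pair is fixed by $X$. It satisfies
\[
\int_0^\infty\bigl(2\log|L:L^\beta_{2s}|-\log|V:V^\alpha_s|\bigr)\,ds=I_1(\beta)-I_1(\alpha)=0.
\]
If $V^\alpha_s=V$, then $L^\beta_{2s}=L$ and the integrand vanishes. Since $I_1(\alpha)>0$, there is an $s$ such that $V^\alpha_s\ne V$ and the integrand is non-negative. Take $U^*=V^\alpha_s$ and $L^*=L^\beta_{2s}$.
\end{proof}

\begin{prop}\label{prop:class2}
Every nilpotent group $Y$ has a characteristic subgroup of class at most $2$ and index at most $|Y'|^2$.
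\end{prop}
\begin{proof}
Among the characteristic subgroups $N$ of $Y$ maximizing $|N|/|N'|^2$, choose one of least order. Then $|N|\ge|Y|/|Y'|^2$. Let $\gamma_i$ denote the terms of the lower central series of $N$, and suppose that $\gamma_3\ne1$.

Put $V=N/\gamma_2$ and $L=\gamma_2/\gamma_3$, and take a non-principal linear character $\zeta$ of $\gamma_3/\gamma_4$. The pairing $L\times V\to\mathbb{C}^*$ given by $(b,z)\mapsto\zeta([b,z])$ is non-trivial. Its kernels $L_0\le L$ and $U\le V$ therefore satisfy $|L:L_0|=|V:U|>1$. For $x,y\in U$ and $z\in V$, the Jacobi identity gives
\[
\zeta([[x,y],z])=\zeta([[y,z],x])^{-1}\zeta([[z,x],y])^{-1}=1.
\]
Thus $[U,U]\le L_0$. Apply Lemma~\ref{lem:average} with $X=\Aut(N)$, and let $M$ be the preimage of $U^*$ in $N$. This is a proper characteristic subgroup of $N$, and $|N:M|\le|L:L^*|^2\le|N':M'|^2$. This contradicts the choice of $N$.
\end{proof}

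\section{Proof of Theorem~\ref{thm:group}}\label{sec:group}
Subnormal subgroups of $R_m(G)$ are subnormal in $G$. By Corollary~\ref{cor:radical} and Lemma~\ref{lem:easy}\eqref{easy2}, we may therefore replace $G$ and $H$ by $R_m(G)$ and $H\cap R_m(G)$. So assume that $G\in\cX_m$. Put $F=F(G)$. Every subgroup of $F$ is subnormal in $G$, and hence $H\cap F=1$.

By theorems of Gasch\"utz~\cite[Section~III.4]{Hup}, the group $V=F/\Phi(G)$ is the Fitting subgroup of $G/\Phi(G)$, and it is a direct product of abelian minimal normal subgroups $V_1,\dots,V_k$ of $G/\Phi(G)$. Put $C=C_G(V)$. Each affine group $V_i\rtimes(G/C_G(V_i))$ is primitive and lies in $\cX_m$. By Theorem~\ref{thm:quoted}\eqref{q3}, there are $t=O(m)$ vectors in $V_i$ whose common centralizer in $G$ is $C_G(V_i)$. Combining the coordinates gives $t$ elements of $V$ with common centralizer $C$. Lift them to $x_1,\dots,x_t\in F$. By Lemma~\ref{lem:easy}\eqref{easy1},
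\[
H\cap H^{x_1}\cap\dots\cap H^{x_t}\le C.
\]
By Lemma~\ref{lem:easy}\eqref{easy2}, it remains to show that $O(m)$ conjugates of $K=H\cap C$ meet trivially.

Since $V$ is central in $C/\Phi(G)$, the preimage there of an abelian normal subgroup of $C/F$ is nilpotent and subnormal in $G/\Phi(G)$, and so it equals $V$. Thus the socle of $C/F$ is a product $M=T_1\times\dots\times T_\ell$ of non-abelian simple groups, and $C/F$ embeds in $\Aut(M)$. The group $K$ embeds in $C/F$, but its image may contain some of the $T_i$. We remove them with one more conjugate.

Let $J=\{i\mid T_i\le KF/F\}$. For $i\in J$, let $S_i$ be the subgroup of $K$ mapping isomorphically onto $T_i$. These subgroups commute pairwise. Each $S_iF$ is subnormal in $G$, whereas $S_i$ is not, so $S_i$ does not centralize $F$. Hence $S_i$ acts faithfully on $O_{p_i}(G)$ for some prime $p_i$. Choose $s_i\in S_i$ of prime order different from $p_i$. By coprime action, $s_i$ acts non-trivially on the Frattini quotient of $O_{p_i}(G)$.

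For a prime $p$, the group $A_p=\langle s_i\mid p_i=p\rangle$ is an abelian $p'$-group. Decompose $O_p(G)/\Phi(O_p(G))$ into irreducible $A_p$-modules, and choose $y_p\in O_p(G)$ with non-zero component in each summand. As $A_p$ is abelian, an element of $A_p$ centralizing $y_p$ acts trivially on every summand. Therefore no $s_i$ centralizes $y=\prod_py_p$.

Put $K_1=K\cap K^y=C_K(y)$. It contains no $S_i$, so $K_1F/F$ contains no $T_i$. By Proposition~\ref{prop:product}, $O(m)$ conjugates of $K_1$ meet inside $F$. Since $K_1\cap F=1$, they meet trivially.\qed

\section{Proof of Theorem~\ref{thm:base}}\label{sec:base}
By Lemma~\ref{lem:local}, $G_v\in\cX_m$ for $m=\max\{5,d+1\}$. If $G_v$ contains no non-identity subnormal subgroup of $G$, then Theorem~\ref{thm:group} gives part~\eqref{base1}.

Otherwise $G_v$ contains a simple subnormal subgroup of $G$. If part~\eqref{base2} fails, then this subgroup lies in $F(G)$ by Lemma~\ref{lem:notPX}, and so some $O_p(G)$ is not semiregular. Let $N$ be minimal among the normal $p$-subgroups of $G$ that are not semiregular. Then $\Phi(N)$ is semiregular, and part~\eqref{base3} holds.\qed

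\section{Proof of Theorem~\ref{thm:order}}\label{sec:order}
Throughout this section, $\Gamma$ is a connected $d$-valent graph on $n$ vertices, $G\le\Aut(\Gamma)$ is vertex-transitive, and $m=\max\{5,d+1\}$.

\subsection{Proof of the bound on fixed vertices and edges}\label{sec:fix}
Assume that $(\Gamma,G)$ is not a Praeger-Xu pair, and put $F=F(G)$. Apply Thompson's critical subgroup theorem~\cite[Theorem~5.3.11]{Gor} to each Sylow subgroup of $F$. We obtain a characteristic subgroup $P$ of $F$, of class at most $2$, with $C_F(P)=Z(P)$. By Lemma~\ref{lem:notPX}, $Z(P)$ is semiregular.

Put $K=C_G(P)$, so that $K\cap F=Z(P)$. By Lemma~\ref{lem:notPX}, $K_v$ contains no simple subnormal subgroup of $K$. So Theorem~\ref{thm:group} provides a base $B\subseteq V\Gamma$ for $K$ with $|B|=O(m)$. In particular,
\begin{equation}\label{eq:K}
|C_G(F)|\le|K|\le n^{O(m)}.
\end{equation}
Every $G$-translate of $B$ is a base for $K$, and hence meets the support of each $g\in K\setminus\{1\}$. Averaging over the translates shows that $g$ moves at least $n/|B|$ vertices.

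Next, let $h\in P\setminus\{1\}$ fix a vertex $u$. Then $h\notin Z(P)$. For $x\in P$, the element $h$ fixes $u^x$ if and only if $h^{-1}xhx^{-1}$ lies in $P_u\cap Z(P)=1$. So $h$ fixes at most half of $u^P$. It follows that every non-identity element of $P$ moves at least $n/2$ vertices. If $g\in G\setminus K$, then $1\ne g^{-1}g^x\in P$ for some $x\in P$, and hence $g$ moves at least $n/4$ vertices.

Finally, if $g$ moves $u$, then the only edge at $u$ that $g$ can fix is $\{u,u^g\}$. An automorphism moving $s$ vertices therefore moves at least $(d-1)s/2$ of the $dn/2$ edges. This proves part~\eqref{order1}.\qed

\subsection{A normal series of bounded length}
In this subsection Praeger-Xu pairs are allowed.

\begin{lem}\label{lem:step}
Let $N$ be a minimal normal subgroup of $G$ which is abelian or unfaithful on its orbits, and let $X$ be the kernel of $G$ on $\Gamma/N$. Suppose that $X$ is not semiregular. Then $\Gamma/N$ has valency less than $d$. Moreover, there are normal subgroups $C\le Y\le X$ of $G$ such that $X/Y$ and $Y/C$ lie in $\cV_d$, and $C$ is semiregular or lies in $\cV_d$.
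\end{lem}
\begin{proof}
By Lemma~\ref{lem:local}, two neighbours of $v$ lie in the same $X$-orbit, so the valency drops. Let $Y$ be the kernel of $X$ on the set of $N$-orbits on arcs. At most $d$ of these orbits start in a given $N$-orbit on vertices, and hence $X/Y\in\cV_d$. We have $Y=NY_{vw}$ for every arc $(v,w)$. If $N$ is semiregular, then $Y_v=Y_{vw}$ for every arc, so $Y$ is semiregular and we take $C=Y$.

Suppose that $N$ is not semiregular, and put $C=C_Y(N)$. We show that $N$ and $Y/C$ lie in $\cV_d$.

If $N$ is abelian, choose an arc with $N_{vw}<N_v$. Both subgroups are normalized by $Y=NY_{vw}$, and $|N_v:N_{vw}|\le d$. By Clifford's theorem, $N$ is a direct product of irreducible $Y$-modules of equal order, and this order is at most $d$. So $N$ and $Y/C$ lie in $\cV_d$.

If $N$ is non-abelian, then the set of its simple factors fixing a given vertex is non-empty, and it is not the same for all vertices. Hence there is an arc $(v,w)$ such that the product $Q$ of the factors fixing $v$ but not $w$ is non-trivial. The group $Q$ acts faithfully on $\Gamma(v)$, so $N\in\cV_d$. Also, $Y=NY_{vw}$ normalizes $Q$ and induces the same automorphisms on it as $QY_{vw}$ does. The kernel of $QY_{vw}$ on $\Gamma(v)$ meets $Q$ trivially, and so centralizes it. Thus $Y/C_Y(Q)$ is a section of $\Sym(d)$. The $G$-conjugates of $Q$ generate $N$, whence $Y/C\in\cV_d$.

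In both cases, $C$ preserves each $N$-orbit and centralizes the transitive group that $N$ induces on it. Therefore the group induced by $C$ on this orbit is isomorphic to a section of $N$. Hence $C\in\cV_d$.
\end{proof}

\begin{prop}\label{prop:series}
There are normal subgroups $1=N_0\le N_1\le\dots\le N_k$ of $G$, with $k\le6d+1$, such that
\begin{enumerate}
\item\label{s1} $N_i\cap G_v\le N_{i-1}$ for all but at most $3d$ indices $i\ge1$, and $N_i/N_{i-1}\in\cV_d$ for the remaining indices;
\item\label{s2} $N_k$ contains every soluble normal subgroup of $G$;
\item\label{s3} $N_k$ contains the pointwise stabilizer of some $O(m)$ vertices.
\end{enumerate}
\end{prop}
\begin{proof}
If $G$ has a minimal normal subgroup $N$ which is abelian or unfaithful on its orbits, pass to $\Gamma/N$ and to the group induced on it by $G$. Repeat this as long as possible, and take preimages in $G$ of the successive kernels. By Lemma~\ref{lem:step}, at most $d$ of the kernels fail to be semiregular on the graph where they arise. Refine each of those steps into three, as in the lemma. A semiregular step gives a factor with $N_i\cap G_v\le N_{i-1}$, and consecutive factors of this kind can be merged. This gives~\eqref{s1} and the bound on $k$.

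When the process stops, $G/N_k$ has no abelian minimal normal subgroup, which gives~\eqref{s2}. Its minimal normal subgroups are faithful on their orbits on $\Gamma/N_k$. So, as in the proof of Lemma~\ref{lem:notPX}, no simple subnormal subgroup of $G/N_k$ fixes a vertex. Theorem~\ref{thm:group} now gives~\eqref{s3}.
\end{proof}

By~\eqref{s1}, the exponent of $N_k\cap G_v$ divides $(d!)^{3d}$. We obtain the following.

\begin{cor}\label{cor:exp}
Let $G$ be a vertex-transitive group of automorphisms of a finite connected graph of valency $d\ge2$. Then there are $O(d)$ vertices whose pointwise stabilizer has exponent dividing $(d!)^{3d}$. If $G$ is soluble, then the exponent of $G_v$ divides $(d!)^{3d}$.
\end{cor}

\subsection{Proof of the bound on the order}
Assume again that $(\Gamma,G)$ is not a Praeger-Xu pair. We first bound the order of $F=F(G)$.

Let $N\unlhd G$ be nilpotent of class at most $2$. By Lemma~\ref{lem:notPX}, $N'$ is semiregular. So $N_v$ is an abelian subgroup of index at most $n$ in $N$. By the theorem of Chermak and Delgado~\cite[Theorem~1.41]{Isa}, $N$ has a characteristic abelian subgroup of index at most $n^2$. That subgroup is semiregular too, and hence $|N|\le n^3$. Proposition~\ref{prop:class2} now yields
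\begin{equation}\label{eq:recursion}
|Y|\le n^3|Y'|^2\qquad\text{for every nilpotent }Y\unlhd G.
\end{equation}

Intersect the series of Proposition~\ref{prop:series} with $F$, and write $F_i=F\cap N_i$. Then $F_k=F$. If $N_i\cap G_v\le N_{i-1}$, then $|F_i:F_{i-1}|\le n$. Otherwise $F_i/F_{i-1}$ is a nilpotent group in $\cV_d$. Its Sylow subgroups are sections of direct powers of Sylow subgroups of $\Sym(d)$, so its derived length is at most $d$; we insert its derived series. The result is a $G$-invariant series of $F$ of length $O(d^2)$. By~\eqref{eq:recursion}, consecutive terms $Y_0\le Y$ satisfy $|Y|\le n^3|Y_0|^2$. Therefore
\begin{equation}\label{eq:F}
|F|\le n^{2^{O(d^2)}}.
\end{equation}

It remains to bound $|G|$ in terms of $n$ and $|F|$. Put $R=R_m(G)$, so that $F(R)=F$. By Corollary~\ref{cor:radical}, applied to $G_v$, we have $|G:R|\le n^{O(m)}$.

Let $D$ be the intersection of the centralizers in $R$ of the factors of an $R$-chief series of $F$. For each such factor $V$, Theorem~\ref{thm:quoted}\eqref{q3} gives $|R:C_R(V)|\le|V|^{O(m)}$. Hence $|R:D|\le|F|^{O(m)}$.

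Let $E$ be the product of the components of $R$, and write $E/Z(E)=T_1\times\dots\times T_\ell$ with each $T_i$ simple. Since $E$ centralizes $F$, we have $|E|\le n^{O(m)}$ by~\eqref{eq:K}. The group $R/C_R(E)$ embeds in $\Aut(E/Z(E))$, and $|\Aut(T_i)|\le|T_i|^2$. By Theorem~\ref{thm:quoted}\eqref{q4},
\[
|D:C_D(E)|\le m^\ell|E|^2\le|E|^{O(m)}\le n^{O(m^2)}.
\]

Finally, put $D_0=C_D(E)$. The subgroup $C_{D_0}(F)$ centralizes $F^*(R)=FE$, so it lies in $F$. As $D_0$ centralizes all $R$-chief factors within $F$, this subgroup lies in the hypercentre of $D_0$. The quotient $D_0/C_{D_0}(F)$ acts faithfully on $F$ and centralizes the factors of a normal series, so it is nilpotent. Thus $D_0$ is a nilpotent normal subgroup of $R$, and $D_0\le F$.

Combining these estimates gives $|G|\le n^{O(m^2)}|F|^{O(m)}$. By~\eqref{eq:F}, part~\eqref{order2} holds with $f(d)=2^{O(d^2)}$.\qed

\end{document}
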